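\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\p}[1]{\mathbf{P}\left\{#1\right\}}
\newcommand{\e}{\mathbf{E}}
\newcommand{\I}[1]{\mathbf{1}_{[#1]}}
\newcommand{\hyt}{\mathrm{ht}}
\newcommand{\wid}{\mathrm{wid}}
\newcommand{\dstat}{\mathrm{n}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The height of a random tree with arbitrary given degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every degree sequence, the height of a uniformly random tree with those degrees equals an explicit deterministic quantity plus an error of the order of the height of a typical node. We prove upper tail bounds for this error, and for the height of a random node, which are optimal up to universal constants for every degree sequence. We also obtain matching bounds on the lower tail of the height, the limit law of its fluctuations, and a necessary and sufficient condition for Gromov--Hausdorff tightness. As an application, we prove two conjectures of Donderwinkel and Khanfir on the product of the height and the width.

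The main tool is an identity in law between repeatedly deleting all leaves of the tree and iterating the function which counts the distinct letters in a prefix of a random word.
\end{abstract}

\maketitle

\section{\bf Introduction}\label{sec:intro}

In this paper we locate the height of a random plane tree with given degrees, and describe its fluctuations and its tails. Our bounds are non-asymptotic and two-sided, and they require no regularity of the degrees.

The \emph{degree} of a node $v$ of a rooted tree is its number of children, and its \emph{height} $|v|$ is its distance from the root. We write $\hyt(T)$ for the greatest height of a node of $T$, and $\wid(T)$ for the greatest number of nodes of $T$ having the same height. A tree has \emph{degree statistics} $\dstat=(\dstat(k),k\ge0)$ if it has $\dstat(k)$ nodes of degree $k$ for each $k$.

Fix the degree statistics $\dstat$ of a tree with $n$ nodes and $m=n-1$ edges, and list the degrees as $d_1\ge\dots\ge d_n$. Let $T$ be a uniformly random plane tree with these statistics, and let $V$ be a uniformly random node of $T$. Set
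\[
\sigma=\Big(\sum_{i=1}^n d_i(d_i-1)\Big)^{1/2},\qquad \ell=\frac m\sigma .
\]
If $\sigma=0$ then $T$ is a path, so we assume that $\sigma>0$. Addario-Berry, Brandenberger, Hamdan and Kerriou \cite[Theorem 1.1]{ABHK} proved a universal stretched exponential tail bound for $|V|/\ell$, and raised the question of what form an optimal bound should take. We answer this question, both for $|V|$ and for the height of the whole tree.

Two definitions are needed. First, discarding one leaf from $\dstat$ gives a probability distribution $\nu$ with mean one: $\nu(0)=(\dstat(0)-1)/m$ and $\nu(k)=\dstat(k)/m$ for $k\ge1$. Let $q_j$ be the probability that an unconditioned Bienaym\'e (Galton--Watson) tree with offspring distribution $\nu$ has height at least $j$, and put
\[
h=\min\{j\ge0: q_j\le 1/\sigma\}.
\]
Second, for $0\le t\le m$ let
\[
\rho(t)=\sum_{i:d_i\ge1}\big(1-(1-t/m)^{d_i}\big),\qquad \psi(t)=t-\rho(t),
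\]
and for $x>0$ let
\[
\Lambda(x)=\begin{cases}x\log\big(\rho^{-1}(x)/x\big)&\text{if }x<\rho(m)=n-\dstat(0),\\ \infty&\text{otherwise.}\end{cases}
\]
Throughout, $c$ and $C$ denote positive \emph{universal} constants.

\begin{thm}\label{thm:main}
For all degree statistics $\dstat$ and all $x\ge\ell$,
\begin{align}
\p{|\hyt(T)-h|\ge Cx}&\le Ce^{-\Lambda(x)}, & \p{\hyt(T)\ge h+x}&\ge ce^{-\Lambda(Cx)},\label{eq:mainht}\\
\p{|V|\ge Cx}&\le Ce^{-\Lambda(x)}, & \p{|V|\ge x}&\ge ce^{-\Lambda(Cx)}.\label{eq:mainV}
\end{align}
Moreover, $\e|\hyt(T)-h|\le C\ell$ and $ch\le\e\,\hyt(T)\le Ch$.
\end{thm}

For $x\ge\ell$ we always have $\Lambda(x)\ge x/(3\ell)$ and $\Lambda(x)\ge(\dstat(0)-1)x^2/m^2$; see Lemma~\ref{lem:basic}. Thus, up to constants, \eqref{eq:mainV} contains both bounds of \cite[Theorem 1.1]{ABHK}. Also, $\hyt(T)/h\to1$ in $L^1$ whenever $h/\ell\to\infty$. The next theorem treats atypically short trees.

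\begin{thm}\label{thm:short}
For all degree statistics $\dstat$ and integers $j$,
\begin{align*}
\p{\hyt(T)\le j}&\le Ce^{-cn(q_j-q_{j+1})}&&\text{if }j\ge0,\\
\p{\hyt(T)\le Cj}&\ge ce^{-Cn(q_j-q_{j+1})}&&\text{if }j\ge n/\dstat(0)+\log n.
\end{align*}
\end{thm}

Neither term can be dropped from the restriction on $j$: every tree has height at least $m/\dstat(0)$, and binary trees have height at least $\log_2n-1$.

The next two results concern a sequence of degree statistics, whose index we suppress.

\begin{thm}\label{thm:limit}
Suppose that $\ell\to\infty$, that $\sigma\to\infty$, and that $d_i/\sigma\to\theta_i$ for each $i\ge1$. Put $\theta_0^2=1-\sum_{i\ge1}\theta_i^2$. Let $(\Pi_i,i\ge0)$ be independent rate-one Poisson counting processes, and set
\[
\cQ(s)=\Pi_0(\theta_0^2s^2/2)+\sum_{i\ge1}(\Pi_i(\theta_is)-1)_+,\qquad \Psi(s)=\e\,\cQ(s).
\]
Then, in distribution and with all moments,
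\[
\frac{\hyt(T)-h}{\ell}\longrightarrow Z:=\int_0^\infty\Big(\frac1{1+\cQ(s)}-\frac{\I{s\ge1}}{\Psi(s)}\Big)\,\mathrm ds ,
\]
where the integral almost surely converges absolutely.
\end{thm}

The condition on $d_i/\sigma$ always holds along a subsequence. The theorem does not require the trees to have a compact scaling limit, and we can say exactly when such limits exist along subsequences.

\begin{thm}\label{thm:tight}
Suppose that $\ell\to\infty$. The trees $T$, with distances divided by $\ell$, are tight for the Gromov--Hausdorff topology if and only if $\sigma q_{\lceil\eps\ell\rceil}$ is bounded for each $\eps>0$.
\end{thm}

Simply generated trees and finite Bienaym\'e trees are uniform given their degree statistics, so the preceding bounds apply to them conditionally. Here is one consequence.

\begin{thm}\label{thm:product}
For all degree statistics $\dstat$ and all $p\ge1$,
\begin{equation}\label{eq:product}
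\p{\hyt(T)\,\wid(T)\ge Cn(p^{1/2}\log\sigma+p)}\le Ce^{-p}.
\end{equation}
Consequently, every simply generated or conditioned Bienaym\'e tree $T_n$ of size $n\ge3$ satisfies
\begin{equation}\label{eq:product2}
\p{\hyt(T_n)\,\wid(T_n)\ge sn\log n}\le Ce^{-c\min(s^2,\,s\log n)}\qquad\text{for all }s>0,
\end{equation}
and the unconditioned Bienaym\'e tree $T_\mu$ with any offspring distribution $\mu$ satisfies
\begin{equation}\label{eq:product3}
\e\Big[\frac{\hyt(T_\mu)\,\wid(T_\mu)}{|T_\mu|}\,;\ |T_\mu|<\infty\Big]\le C.
\end{equation}
\end{thm}

\subsection{Discussion}
Sub-Gaussian upper bounds on the height in the finite variance regime go back to \cite{A12,ADJ}. Marzouk \cite{Mar} proved a universal exponential tail bound for $|V|/\ell$. Addario-Berry and Donderwinkel \cite{AD} removed the polylogarithmic factors from the height bounds of \cite{ABHK}, and proved sub-Gaussian bounds on the scale $n/(n-\dstat(1))^{1/2}$.

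The closest earlier result is due to Blanc-Renaudie \cite[Section 1.1]{BR}. In our notation, it states that for $0\le x\le m$,
\begin{equation}\label{eq:BR}
\p{c\,\hyt(T)>x+\int_\ell^m\frac{\mathrm dt}{\psi(t)}}\le Ce^{-c\psi(x)}.
\end{equation}
(After rescaling its argument, his function $\psi^{\mathcal D}$ is, like $\psi$, within constant factors of $\sum_{i:d_i\ge2}\min(u_i,u_i^2)$, where $u_i=d_it/m$.) All these are upper bounds which lose at least a constant factor in the height. Theorem~\ref{thm:main} is two-sided, and its error is additive.

Blanc-Renaudie conjectured that \eqref{eq:BR} is optimal up to multiplicative constants and additive logarithmic terms. Lemma~\ref{lem:basic} shows that the integral in \eqref{eq:BR} is $h+O(\log\sigma)$, and that $\Lambda(x)\le4\psi(x)$ if $x\le m/2$ and $\psi(x)<x/4$. Theorem~\ref{thm:main} therefore confirms the conjecture for the integral term in all cases, and for the tail when $\ell\le x\le cn$ and $\psi(x)\le cx$. Outside this range the true exponent may be much larger than $\psi$. For example, take $\lfloor n^{1/2}\rfloor$ nodes of degree one, and just one other non-leaf node. Then $\psi(x)\le x$, but $\Lambda(x)\asymp x\log n$ for $2\le x\le\lfloor n^{1/2}\rfloor$. In this example the integral has order $\log n$, whereas $h=O(1)$.

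A sufficient integral condition for Gromov--Hausdorff--Prokhorov convergence is also given in \cite{BR}. The criterion in Theorem~\ref{thm:tight} is an analogue of the extinction condition of Duquesne and Le Gall \cite{DLG} for Bienaym\'e forests. Laws of large numbers for the height were known for certain conditioned Bienaym\'e trees with regularly varying offspring distributions \cite{Kor,ADK}.

Two cases of Theorem~\ref{thm:limit} are particularly simple. If $\theta_1=1$ then, up to a shift, $Z$ is the sum of independent exponential and Gumbel variables. If $\theta_0=1$ then $Z+2=\sum_{k\ge1}(Y_k-Y_{k-1})/k$, where $Y_0=0$ and $Y_1<Y_2<\cdots$ are the points of a Poisson process of intensity $s\,\mathrm ds$. Considering binary trees shows that this series has the law of the height of the Brownian continuum random tree. When $\ell$ or $\sigma$ stays bounded, $(\hyt(T)-h)/\ell$ is still tight, but we do not identify its limit points.

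Finally, Donderwinkel and Khanfir \cite{DK} proved \eqref{eq:product2} with right-hand side $230s^{-2/13}$. In \cite[Section 1.3]{DK} they conjecture that the decay is at least exponential, and that \eqref{eq:product3} holds. Theorem~\ref{thm:product} proves both statements.

\subsection{Notation}
The values of $c$ and $C$ may change from one occurrence to the next. We write $a\vee b$ and $a\wedge b$ for the maximum and minimum, $a_+=a\vee0$, and $(a)_k=a(a-1)\cdots(a-k+1)$. Set $t_j=mq_j$. If $f$ is the generating function of $\nu$ then $\rho(t)=m(1-f(1-t/m))$, so
\[
t_0=m,\qquad t_{j+1}=\rho(t_j)=t_j-\psi(t_j),\qquad h=\min\{j:t_j\le\ell\}.
\]

\section{\bf An overview of the proofs}

\subsection{\bf A sampler for the height of the tree}
Define the \emph{rank} of a node to be the height of the subtree rooted at it. Let $X_j$ be the number of non-root nodes of $T$ of rank at least $j$. This is the number of edges which survive $j$ rounds of deleting all leaves, and $\hyt(T)=\min\{j:X_j=0\}$.

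Let $W=(W_1,\dots,W_m)$ be a uniformly random word in which each letter $i\in\{1,\dots,n\}$ appears $d_i$ times. For $0\le k\le m$ let
\[
R(k)=|\{W_1,\dots,W_k\}|,\qquad Q(k)=k-R(k),\qquad \Phi(k)=(R(k)-1)_+ .
\]
Write $\pi_k=\p{R(k)=k}$, with $\pi_k=0$ for $k>m$.

\begin{prop}\label{prop:sampler}
We may couple $T$ and $W$ so that $X_0=m$ and $X_{j+1}=\Phi(X_j)$ for all $j\ge0$. Also, $\p{|V|\ge k}=(1-k/n)\pi_k$ for all integers $k\ge1$.
\end{prop}

We use this coupling from now on. Let $N(k)$ be the number of iterations of $\Phi$ needed to bring $k$ to $0$. Since $\Phi$ is non-decreasing, so is $N$. Moreover $N(k)\le k$, with equality if $R(k)=k$, and
\begin{equation}\label{eq:split}
\hyt(T)\le j+N(X_j),\qquad\text{with equality if }X_j>0.
\end{equation}

The random map $\Phi$ is close to $\rho$. The central estimate of the paper says that the relative errors are summable along an orbit, however many steps it takes.

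\begin{prop}\label{prop:track}
For all $0<t\le m$ and $0<\eps\le1$,
\[
\p{\sup_{j\ge0}\Big|\log\frac{X_j\vee t}{t_j\vee t}\Big|>\eps}\le C\exp(-c\eps^4\psi(t)).
\]
\end{prop}

The end of the orbit depends only on a short prefix of $W$, and is controlled as follows.

\begin{prop}\label{prop:prefix}
\begin{enumerate}
\item[(a)] If $\ell\le x<\rho(m)$ and $k=m\wedge\lfloor2\rho^{-1}(x)\rfloor$, then $\p{N(k)\ge Cx}\le2e^{-\Lambda(x)/4}$.
\item[(b)] If $x\ge\ell$ and $r\ge Cx$ is an integer, then $\pi_r\le Ce^{-c\Lambda(x)}$.
\item[(c)] For all integers $k\ge1$ we have $\pi_k\ge ce^{-\Lambda(Ck)}$.
\end{enumerate}
\end{prop}

\subsection{\bf From the sampler to Theorem~\ref{thm:main}}
We first collect the deterministic facts we need.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] For $0<s\le t\le m$ we have $\rho(s)\le\rho(t)\le(t/s)\rho(s)$ and $(t/s)\psi(s)\le\psi(t)\le(t/s)^2\psi(s)$. Also, $\psi(m)=\dstat(0)-1$.
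\item[(b)] We have $1<\ell\le m/\sqrt2$ and $\psi(t)\le t^2/(2\ell^2)$. If $t\ge\ell$ then $\psi(t)\ge t/(3\ell)$.
\item[(c)] If $x\ge\ell$ and $t_j\le x$, then $h\le j+1+3\ell\log(x/\ell)\le j+3x-2$.
\item[(d)] The ratio $\Lambda(x)/x$ is non-decreasing, and $\psi(x)\le\Lambda(x)\le\psi(\rho^{-1}(x))$ for $x<\rho(m)$. In particular, $\Lambda(x)\ge x/(3\ell)$ for $x\ge\ell$, and $\Lambda(x)\le4\psi(x)$ if $x\le m/2$ and $\psi(x)<x/4$.
\item[(e)] We have $h-1\le\int_\ell^m\mathrm dt/\psi(t)\le h+4\log\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\psi'(t)=\sum_{i:d_i\ge2}(d_i/m)(1-(1-t/m)^{d_i-1})$ is increasing and concave, vanishes at $0$, and is at most $1$. Since $\rho(0)=\psi(0)=0$, this gives (a).

For (b), note that $2\le\sigma^2\le m(m-1)$. Since $d_i-2\le\sigma$, Bernoulli's inequality gives $\ell^{-2}(1-t/\ell)\le\psi''(t)\le\ell^{-2}$. Integrating twice yields the upper bound on $\psi$, and also $\psi(\ell)\ge1/3$; now use (a). Part (c) follows, because $t_{i+1}\le t_ie^{-1/(3\ell)}$ whenever $t_i\ge\ell$.

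For (d), monotonicity follows from (a). With $t=\rho^{-1}(x)$ we have
\[
\psi(x)\le x\psi(t)/t=x(1-x/t)\le x\log(t/x)\le t-x=\psi(t).
\]
If $x\le m/2$ and $\psi(x)<x/4$ then $\rho(2x)>x$, so $t<2x$ and $\psi(t)\le4\psi(x)$.

For (e), let $\rho(t)\le s\le t$. We claim that $\psi'(t)\le4\psi(s)/s$. If $t\le2s$ this follows from the concavity of $\psi'$. If $t>2s$ then $\rho(2s)\le s$, so $\psi(s)\ge\psi(2s)/4\ge s/4$, and the claim holds as $\psi'\le1$. Since $t-s\le\psi(t)$, we get
\[
0\le\frac1{\psi(s)}-\frac1{\psi(t)}\le\frac{\psi'(t)}{\psi(s)}\le\frac4s .
\]
The interval $[t_{j+1},t_j]$ has length $\psi(t_j)$. These intervals lie in $[\ell,m]$ for $j\le h-2$, and those with $j\le h-1$ cover $[\ell,m]$. Integrating the last display with $t=t_j$ and summing proves (e).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\ell\le x<\rho(m)$, put $t=\rho^{-1}(x)$ and $j=j(x)=\min\{i:t_i\le t\}\ge1$. Then $t_j>x\ge t_{j+1}$, so by Lemma~\ref{lem:basic}(c),
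\begin{equation}\label{eq:hj}
j<h\le j+2+3\ell\log(x/\ell)\le j+3x.
\end{equation}
Let $F_x$ be the event that $X_{j-1}>t/2$ and $X_j\le2t$. Proposition~\ref{prop:track}, applied at level $t/2$ with $\eps=1/2$, gives
\begin{equation}\label{eq:Fx}
\p{F_x^c}\le Ce^{-c\psi(t)}\le Ce^{-c\Lambda(x)}.
\end{equation}

We begin with the upper bounds. On $F_x$ we have $j\le\hyt(T)\le j+N(m\wedge\lfloor2t\rfloor)$. Hence \eqref{eq:hj}, \eqref{eq:Fx} and Proposition~\ref{prop:prefix}(a) show that
\[
\p{|\hyt(T)-h|\ge Cx}\le Ce^{-c\Lambda(x)}.
\]
This also holds if $x\ge\ell\vee\rho(m)$, since then $\hyt(T)\le\rho(m)=t_1\le x$ and $h\le3x$. The same bound holds for $\p{|V|\ge Cx}$, by Propositions~\ref{prop:sampler} and~\ref{prop:prefix}(b). We may assume $c\le1$, and then $c\Lambda(x/c)\ge\Lambda(x)$. Replacing $x$ by $x/c$ gives the upper bounds in \eqref{eq:mainht} and \eqref{eq:mainV}.

The lower bounds are trivial unless $Cx<\rho(m)$, so assume this, with $C$ as large as needed. Then $\lceil x\rceil\le2x\le n/2$, and the lower bound for $|V|$ follows from Propositions~\ref{prop:sampler} and~\ref{prop:prefix}(c).

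For the height, write Proposition~\ref{prop:prefix}(c) as $\pi_k\ge c_1e^{-\Lambda(C_1k)}$, with $C_1\ge2$. Let $k=\lceil Ax\rceil$ and $z=Bk$, for constants $A\ge2$ and $B\ge C_1$. We have $\Lambda(z)\ge(B/C_1)\Lambda(C_1k)$ and $\Lambda(C_1k)\ge1/3$. So by \eqref{eq:Fx} we can fix $B$, not depending on $A$, such that $\p{F_z^c}\le\pi_k/2$. The event $F_z\cap\{R(k)=k\}$ then has probability at least $\pi_k/2\ge ce^{-\Lambda(Cx)}$. On this event, with $j=j(z)$, we have $X_{j-1}>z/2\ge k$, so $\hyt(T)\ge j-1+N(k)=j-1+k$. By \eqref{eq:hj} applied to $z$,
\[
\hyt(T)-h\ge k-3-3\ell\log(Bk/\ell).
\]
As $k/\ell\ge A$ and $\ell>1$, this is at least $k/2\ge x$ if $A$ is large enough.

Finally, integrating \eqref{eq:mainht} and using $\Lambda(x)\ge x/(3\ell)$ gives $\e|\hyt(T)-h|\le C\ell$. It remains to check that both $h$ and $\e\,\hyt(T)$ are at least $c\ell$. The orbit of $\sqrt2\ell\le m$ under $\rho$ has steps of size at most $1$, so $h\ge(\sqrt2-1)\ell$ by monotonicity. For $k=\lfloor\ell\rfloor$, a union bound gives $1-\pi_k\le\binom k2\sigma^2/(m)_2\le1/2$, so $\e\,\hyt(T)\ge k\pi_k\ge\ell/4$.
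\end{proof}

\section{\bf Proof of Proposition~\ref{prop:sampler}}

The encoding below is a rooted form of Neville's second code \cite{Nev}, read backwards. Deo and Micikevicius \cite{DM} observed, for algorithmic purposes, that the diameter of a tree can be read directly from a code of this kind.

Label the nodes of $T$ by $1,\dots,n$, uniformly at random subject to node $i$ having degree $d_i$, and forget the plane structure. Each rooted labelled tree with these degrees has $\prod_id_i!$ plane orderings, so the result is uniform among such trees. There are $m!/\prod_k\dstat(k)!$ plane trees with statistics $\dstat$ (see \cite[(3.1)]{ABHK}), and hence $m!/\prod_id_i!$ rooted labelled trees with the given degrees. This is also the number of possible words $W$.

Given a labelled tree, list its non-root nodes as $v_1,\dots,v_m$ in non-increasing order of rank, breaking ties by label. Let $W_k$ be the parent of $v_k$; then letter $i$ appears $d_i$ times. Let $A_j$ be the set of nodes of rank at least $j$. If $A_j$ is non-empty then it contains the root, so $X_j=(|A_j|-1)_+$. The non-root elements of $A_j$ are $v_1,\dots,v_{X_j}$. A node lies in $A_{j+1}$ precisely if it has a child in $A_j$, so
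\[
A_{j+1}=\{W_1,\dots,W_{X_j}\}\qquad\text{and}\qquad X_{j+1}=\Phi(X_j).
\]
This recursion recovers all ranks from $W$. The ranks determine the root and the list $v_1,\dots,v_m$, and $W$ then gives the parent of each $v_k$. The encoding is thus injective, and so bijective. This proves the first assertion.

For the second, let $s_k=\sum d_{i_1}\cdots d_{i_k}$, the sum being over ordered $k$-tuples of distinct indices. Then
\begin{equation}\label{eq:pik}
\pi_k=s_k/(m)_k\qquad\text{for }1\le k\le m.
\end{equation}
By \cite[Corollary 3.2]{ABHK}, the probability that $|V|\ge k$ and that the ancestors of $V$ at heights $0,\dots,k-1$ have degrees $b_1,\dots,b_k$ is $\prod_ib_i\prod_b(\dstat(b))_{w(b)}/(n)_k$, where $w(b)=|\{i:b_i=b\}|$. Summing over $b_1,\dots,b_k$ gives $\p{|V|\ge k}=s_k/(n)_k=(1-k/n)\pi_k$. \qed

\section{\bf Proof of Proposition~\ref{prop:track}}\label{sec:track}

We embed $W$ in continuous time, in the spirit of the Poissonization used in \cite{CP,ABHK,BR}. Give each letter $i$ a set of $d_i$ tokens, and give the $m$ tokens independent Uniform$[0,m]$ arrival times. Reading the letters in order of arrival produces $W$. Let $K(t)$ be the number of arrivals by time $t$, and let $\tilde R(t)=R(K(t))$ and $\tilde Q(t)=Q(K(t))$. These three processes are non-decreasing, with means $t$, $\rho(t)$ and $\psi(t)$ respectively.

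We use the following case of the inequality of McDiarmid and Reed \cite{MR} for self-bounding functions. Let $Y\ge0$ be a function of independent Bernoulli variables. Suppose that setting any one variable to zero decreases $Y$ by an amount in $[0,1]$, and that these amounts always sum to at most $2Y$. Then
\begin{equation}\label{eq:conc}
\p{|Y-\e Y|\ge y}\le2\exp\Big(-\frac{y^2}{4(\e Y+y)}\Big)\qquad\text{for all }y>0.
\end{equation}
This applies to $K(t)$, $\tilde R(t)$ and $\tilde Q(t)$, as functions of the indicators that the tokens have arrived. In the case of $\tilde Q(t)$, a letter with $b\ge2$ arrivals contributes $b-1$ to $Y$ and $b$ to the sum of the decreases, and other letters contribute to neither.

Write $\kappa=\rho\wedge\psi$ and $\omega_p(y)=p^{1/4}(y\vee p)^{3/4}$.

\begin{lem}\label{lem:uniform}
For $p>0$, let $G_p$ be the event that $|\Phi(k)-\rho(k)|\le\omega_p(\kappa(k))$ for all $1\le k\le m$. Then $\p{G_p^c}\le Ce^{-cp}$.
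\end{lem}

\begin{proof}
It suffices to show, for $p\ge1$, that $G_{33^4p}$ has probability at least $1-Ce^{-cp}$. Let $Y$ be one of $K,\tilde R,\tilde Q$, and let $g$ be its mean function. Consider the grid consisting of $m$ and of the times at which $g$ is an integer multiple of $p/4$. At a grid point $s$, \eqref{eq:conc} gives
\[
\p{|Y(s)-g(s)|\ge\omega_p(g(s))/4}\le2\exp\big(-cp^{1/2}(g(s)\vee p)^{1/2}\big).
\]
These bounds sum to at most $Ce^{-cp}$. Between consecutive grid points $Y$ is monotone and $g$ changes by at most $p/4$. So with probability at least $1-Ce^{-cp}$, all three processes satisfy
\begin{equation}\label{eq:env}
|Y(t)-g(t)|\le\omega_p(g(t))\qquad\text{for all }0\le t\le m.
\end{equation}

Assume \eqref{eq:env}, and let $\tau$ be the $k$th arrival time, so that $|k-\tau|\le\omega_p(\tau)$. If $k\ge32p$, this forces $\tau\ge16p$, hence $\tau\le2k$, and hence $|\tau/k-1|\le2(p/k)^{1/4}$. For $g\in\{\rho,\psi\}$, Lemma~\ref{lem:basic}(a) and the bound $g(k)\le k$ then give $g(\tau)\le4g(k)$ and
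\[
|g(\tau)-g(k)|\le6(p/k)^{1/4}g(k)\le6\omega_p(g(k)).
\]
Using \eqref{eq:env} at time $\tau$, we obtain
\[
|R(k)-\rho(k)|\le32\omega_p(\rho(k))\qquad\text{and}\qquad|Q(k)-\psi(k)|\le32\omega_p(\psi(k)).
\]
These inequalities hold trivially if $k<32p$. Their left-hand sides are equal, so $|\Phi(k)-\rho(k)|\le33\omega_p(\kappa(k))\le\omega_{33^4p}(\kappa(k))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:track}]
If $t\ge\rho(m)$ then $X_j\vee t=t_j\vee t$ for all $j$. Otherwise let $y=\rho^{-1}(t)$, and note that $\kappa(y)\ge\psi(t)$. Let $\delta\le1/2$ be a sufficiently small constant multiple of $\eps$, and put $p=\delta^4\psi(t)$. We may assume that $p\ge1$. By Lemma~\ref{lem:uniform}, it is enough to show that on $G_p$ the supremum in the proposition is at most $C\delta$.

On $G_p$, every integer $k\in[y,m]$ satisfies
\begin{equation}\label{eq:onestep}
|\Phi(k)-\rho(k)|\le(p/\kappa(k))^{1/4}\kappa(k)\le\delta\kappa(k).
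\end{equation}
Let $J=\min\{j:X_j<y\}$. By Lemma~\ref{lem:basic}(a), the map $u\mapsto\log\rho(e^u)$ is $1$-Lipschitz. Thus for all $j\le J$,
\begin{equation}\label{eq:errorsum}
\Big|\log\frac{X_j}{t_j}\Big|\le\sum_{i<J}\Big|\log\frac{X_{i+1}}{\rho(X_i)}\Big|\le2\sum_{i<J}\alpha_i,\qquad
\alpha_i:=\Big(\frac p{\kappa(X_i)}\Big)^{1/4}\frac{\kappa(X_i)}{\rho(X_i)}.
\end{equation}
Call $i<J$ \emph{fast} if $\rho(X_i)<X_i/2$, and \emph{slow} otherwise. Since $\rho(s)/s$ is non-increasing, the fast indices, if there are any, form an interval $\{0,\dots,I\}$.

For fast $i$ we have $\kappa(X_i)=\rho(X_i)$, and \eqref{eq:onestep} gives $\frac12\rho(X_i)\le X_{i+1}\le\frac32\rho(X_i)\le\frac34X_i$. In particular $X_{I+1}\ge t/2$, and
\[
\rho(X_i)\ge\tfrac23X_{i+1}\ge\tfrac23(4/3)^{I-i}X_{I+1}\ge\tfrac13(4/3)^{I-i}t.
\]
Since $\alpha_i=(p/\rho(X_i))^{1/4}$ and $p\le\delta^4t$, the fast indices contribute at most $C\delta$ to $\sum\alpha_i$.

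For slow $i$ we have $\kappa(X_i)=\psi(X_i)\ge\psi(t)X_i/y$, and \eqref{eq:onestep} gives $X_i-X_{i+1}\ge\psi(X_i)/2$. Therefore
\[
\alpha_i\le4\delta y^{1/4}\,\frac{X_i-X_{i+1}}{X_i^{5/4}}.
\]
For $i=J-1$ this is at most $4\delta$. The other slow indices contribute at most $4\delta y^{1/4}\int_y^\infty s^{-5/4}\,\mathrm ds=16\delta$. So \eqref{eq:errorsum} is at most $C\delta$, which deals with all $j\le J$.

In particular $t_J\le e^{C\delta}y$, so $t_{J+1}\le e^{C\delta}t$. Also, since $\rho'\le1$ and $t\ge\psi(t)\ge\delta^{-4}$,
\[
X_{J+1}\le\Phi(\lceil y\rceil)\le(1+\delta)(t+1)\le(1+\delta)^2t.
\]
Both sequences are non-increasing, so for $j>J$ both $X_j\vee t$ and $t_j\vee t$ lie in $[t,e^{C\delta}t]$.
\end{proof}

\section{\bf Proof of Proposition~\ref{prop:prefix}}

\begin{proof}[Proof of (a)]
Let $t=\rho^{-1}(x)$ and $A=t/x$, so that $e^{-\Lambda(x)}=A^{-x}$. If $A\le(4e)^4$ then $N(k)\le2Ax<Cx$ deterministically. So suppose that $A>(4e)^4$.

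Call letter $i$ \emph{heavy} if $d_it\ge m$, and \emph{light} otherwise. Since
\[
x=\rho(t)\ge\tfrac12\sum_i\min(1,d_it/m),
\]
there are at most $2x$ heavy letters, and light letters own at most a fraction $2/A$ of the tokens. By a union bound over sets of positions, for $b\ge2er/A$ the probability that at least $b$ of $W_1,\dots,W_r$ are light is at most
\[
\binom r{\lceil b\rceil}(2/A)^{\lceil b\rceil}\le\Big(\frac{2er}{Ab}\Big)^b.
\]
Apply this with $(r,b)=(k,x\sqrt A)$ and with $(r,b)=(\lfloor2x\sqrt A\rfloor,x)$. In both cases the bound is at most $(4e/\sqrt A)^x\le A^{-x/4}$. Outside these two events, $\Phi(k)\le2x+x\sqrt A\le2x\sqrt A$, and then $\Phi(\Phi(k))\le3x$. Hence $N(k)\le3x+2$.
\end{proof}

\begin{proof}[Proof of (b)]
We may assume that $x<\rho(m)$ and $r\le m$, as otherwise $\pi_r=0$. Take $t$ and $k$ as in (a). If $r\le k$, then $R(r)=r$ implies $N(k)\ge r\ge Cx$, and (a) applies. If $r>k$, then $R(r)=r$ implies $\Phi(k)-\rho(k)=\psi(k)-1$. Since $k\ge t$, this is incompatible with $G_{\psi(t)/16}$ unless $\psi(t)\le2$. In either event, Lemma~\ref{lem:uniform} gives $\pi_r\le Ce^{-c\psi(t)}\le Ce^{-c\Lambda(x)}$.
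\end{proof}

\begin{proof}[Proof of (c)]
We may assume that $4k<\rho(m)$. Let $x=2k\le m/2$ and $t=\rho^{-1}(x)$. By Lemma~\ref{lem:basic}(d), it suffices to prove that $\pi_k\ge ce^{-C\Lambda(x)}$.

Distinct letters arrive independently, and letter $i$ arrives by time $t$ with probability at most $d_it/m$. By Jensen's inequality and \eqref{eq:pik},
\[
k^k\le\e\big[(\tilde R(t)-k)_+^k\big]\le\e\big[(\tilde R(t))_k\big]\le s_k(t/m)^k\le\pi_kt^k.
\]
So $\pi_k\ge(x/(2t))^{x/2}$, which is enough if $t/x\ge33/32$.

Otherwise, $\psi(x)\le\psi(t)=t-x\le x/32$. Let $\xi$ be Binomial$(d,u)$, with $d\ge2$ and $u\le1/2$. Since $(1-u)^{d-1}\le1/(1+(d-1)u)$,
\[
-\frac{\mathrm d}{\mathrm du}\log\p{\xi\le1}=\frac{d(d-1)u}{(1-u)(1+(d-1)u)}\le2d\big(1-(1-u)^{d-1}\big)=2\frac{\mathrm d}{\mathrm du}\e(\xi-1)_+ .
\]
Integrating up to $u=x/m$ and summing over letters gives $\mathbf P\{\tilde Q(x)=0\}\ge e^{-2\psi(x)}$. Chernoff's bound gives $\p{K(x)<k}\le e^{-x/8}$. Hence
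\[
\pi_k\ge e^{-2\psi(x)}-e^{-x/8}\ge(1-e^{-x/16})e^{-2\psi(x)}\ge ce^{-2\Lambda(x)}.\qedhere
\]
\end{proof}

\section{\bf Proof of Theorem~\ref{thm:short}}

To make $T$ short, we let the first $j$ rounds of deletion proceed typically, and then require the remaining tree to be well balanced. The next lemma bounds the cost of this requirement.

\begin{lem}\label{lem:balanced}
Fix any degree statistics of a tree with $k\ge1$ edges and $L$ leaves. A uniformly random tree with these statistics has height at most $C(k/L+\log L)$ with probability at least $e^{-CL}$.
\end{lem}

\begin{proof}
By \cite[Corollary 11]{AD}, for given numbers of leaves and of nodes of degree one, the height is stochastically largest when all other nodes have degree two. So consider such a tree, with $L$ leaves and $M\le k$ nodes of degree one. It is determined by a uniform binary plane tree with $L$ leaves, together with an independent uniform composition $(g_v)$ of $M$ into $2L-1$ non-negative parts. Here $g_v$ is the number of nodes of degree one inserted immediately before the node $v$ of the binary tree.

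Fix a binary tree with $L$ leaves and height $D=\lceil\log_2L\rceil$. It occurs with probability at least $4^{-L}$. Let $a=\lceil k/L\rceil\le2k/L$. Say that a composition is \emph{good} if $g_v<2a$ for all leaves $v$, and $g_v\le a2^{|v|-D}$ for all other $v$. A good composition yields height at most $D+3a$.

Uniform compositions of $0,1,2,\dots$ can be coupled increasingly by P\'olya's urn, so the probability of being good is non-increasing in the total. Now let the $g_v$ instead be independent, with $\p{g_v=i}=(a+1)^{-1}(1+1/a)^{-i}$. This is at least $1/(2e^2a)$ for $0\le i<2a$. Given their sum, the $g_v$ form a uniform composition. If $g_v\ge a$ for all leaves, the sum is at least $M$. So a uniform composition of $M$ is good with probability at least
\[
\p{(g_v)\text{ is good, and }g_v\ge a\text{ for all leaves }v}\ge(2e^2)^{-2L}\prod_{r<D}2^{-(D-r)2^r}.
\]
Since $\sum_{r<D}(D-r)2^r\le2^{D+1}\le4L$, the lemma follows.
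\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Write $w=\psi(t_j)=m(q_j-q_{j+1})$. Since $\hyt(T)\le j$ means that $X_j=0$, the first bound follows from Proposition~\ref{prop:track} with $t=t_j/2$ and $\eps=1/2$.

Now let $j\ge n/\dstat(0)+\log n$. We claim that $t_j/w\le4j$. If $t_j\ge m/2$, then Lemma~\ref{lem:basic}(a) gives $t_j/w\le2m/\psi(m)\le4n/\dstat(0)$. If $t_j<m/2$, then $j$ iterations of $\rho$ bring $2t_j$ to at most $t_j$, in steps of size at most $\psi(2t_j)\le4w$. This proves the claim.

Let $w_0$ be a large universal constant. If $w\le w_0$, then Lemma~\ref{lem:basic}(b) gives $t_j\le3w_0\ell$ and $4j\ge t_j/w\ge2\ell^2/t_j\ge c\ell$. Thus $h\le j+C\ell\le Cj$, and the result follows from Theorem~\ref{thm:main} and Markov's inequality.

If $w>w_0$, let $k=m\wedge\lfloor2t_j\rfloor$ and $L=k-\Phi(k)$, and note that $w\le\psi(k)\le4w$. By Proposition~\ref{prop:track}, and Lemma~\ref{lem:uniform} with $p=w/16$, the event
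\[
F=\{X_j\le k,\ w/2\le L\le6w\}
\]
has probability at least $1/2$. It depends only on $\Phi(k),\dots,\Phi(m)$, and so only on $W_{k+1},\dots,W_m$. Given these letters, $(W_1,\dots,W_k)$ is a uniform arrangement of a fixed multiset. By Proposition~\ref{prop:sampler}, $N(k)$ is then distributed as the height of a uniform tree with given degree statistics, having $k$ edges and $L$ leaves. On $F$ we have $k/L\le16j$ and $\log L\le j$, and $\hyt(T)\le j+N(k)$ by \eqref{eq:split}. Lemma~\ref{lem:balanced} now gives $\p{\hyt(T)\le Cj}\ge\frac12e^{-Cw}$.
\end{proof}

\section{\bf Proofs of Theorems~\ref{thm:limit} and~\ref{thm:tight}}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We first show that $\psi(\ell s)\to\Psi(s)$, and that $Q(\lfloor\ell s\rfloor)\to\cQ(s)$ in the sense of finite-dimensional distributions. Results of this kind appear in \cite{CP,BR}; we include the short argument.

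In the embedding of Section~\ref{sec:track}, each token arrives by time $\ell s$ with probability $s/\sigma$. So for fixed $i$, the arrival process of letter $i$ converges to $(\Pi_i(\theta_is),s\ge0)$. Let $I\to\infty$ sufficiently slowly. Then the contribution of the letters $i\le I$ to $\tilde Q(\ell s)$ converges to $\sum_{i\ge1}(\Pi_i(\theta_is)-1)_+$, as does its mean, and $\sum_{i>I}d_i(d_i-1)/\sigma^2\to\theta_0^2$. Moreover $d_{I+1}/\sigma\to0$. So, uniformly in $i>I$, the probability that letter $i$ arrives at least twice by time $\ell s$, and its expected contribution to $\tilde Q(\ell s)$, both equal $(1+o(1))d_i(d_i-1)s^2/(2\sigma^2)$. With high probability none of these letters arrives three times, and by independence their second arrivals converge to a Poisson process with mean function $\theta_0^2s^2/2$. Thus $\tilde Q(\ell s)\to\cQ(s)$ and $\psi(\ell s)\to\Psi(s)$. We may pass from $\tilde Q$ to $Q$ because $Q$ is monotone, $K(\ell s)/\ell\to s$ in probability, and $\cQ$ has no fixed discontinuities.

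It follows that $\Psi(s)\ge s/3$ for $s\ge1$, and that $\cQ(s)$ satisfies \eqref{eq:conc}. Splitting according to whether $\cQ(s)\ge\Psi(s)/2$, we get, for $s\ge1$,
\[
\e\Big|\frac1{1+\cQ(s)}-\frac1{\Psi(s)}\Big|\le\frac{2\,\e|1+\cQ(s)-\Psi(s)|}{\Psi(s)^2}+Ce^{-c\Psi(s)}\le Cs^{-3/2}.
\]
So the integral defining $Z$ almost surely converges absolutely. Write $Z(y)$ for the same integral over $[0,y]$.

Next, fix $y>1$ and partition $[0,y]$ into short intervals. A step of $\Phi$ from $k\ge1$ has length $1+Q(k)$. Hence, for an interval $(s,s']$ of the partition, the number of visits to $(\ell s,\ell s']$ by the orbit of $\lfloor\ell y\rfloor$ lies between
\[
\frac{\ell(s'-s)}{1+Q(\lfloor\ell s'\rfloor)}\qquad\text{and}\qquad\frac{\ell(s'-s)}{1+Q(\lfloor\ell s\rfloor)},
\]
up to an error $O(1+Q(\lfloor\ell y\rfloor))$, which is tight. Summing, and then letting the mesh tend to zero, gives
\begin{equation}\label{eq:Nlimit}
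\frac{N(\lfloor\ell y\rfloor)}\ell\longrightarrow\int_0^y\frac{\mathrm ds}{1+\cQ(s)}\qquad\text{in distribution.}
\end{equation}
Let $j=\min\{i:t_i\le\ell y\}$. For large $\sigma$ we have $j\ge1$, so $\ell y-y^2/2\le\rho(\ell y)\le t_j\le\ell y$. The same argument, applied to $\rho$, shows that $(h-j)/\ell\to\int_1^y\mathrm ds/\Psi(s)$.

Now take $y$ large, and put $\eps=y^{-1/8}$ and $y_\pm=ye^{\pm2\eps}$. Apply Proposition~\ref{prop:track} with $t=\ell y/4$, for which $\psi(t)\ge y/12$. For large $\ell$, with probability at least $1-Ce^{-c\sqrt y}$ we have $\ell y_-\le X_j\le\ell y_+$. By \eqref{eq:split}, $(\hyt(T)-h)/\ell$ then lies between the two quantities
\[
\frac{N(\lfloor\ell y_\pm\rfloor)}\ell-\frac{h-j}\ell .
\]
By \eqref{eq:Nlimit}, these converge in distribution to $Z(y_\pm)+\int_y^{y_\pm}\mathrm ds/\Psi(s)$. The last integral is at most $6\eps$ in absolute value. Letting $y\to\infty$ proves convergence in distribution. The moments converge because Theorem~\ref{thm:main} gives uniform exponential tails for $(\hyt(T)-h)/\ell$.
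\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
By Gromov's compactness criterion, tightness of the rescaled trees is equivalent to tightness of their diameters and, for each radius, of their covering numbers. Let $j=\lceil\eps\ell\rceil$, and note that $\sigma q_j=t_j/\ell$.

Suppose that $t_j/\ell$ is bounded. Proposition~\ref{prop:track} with $t=\ell y$ shows that $\p{X_j>3\ell y}\le Ce^{-cy}$ for all large $y$ (trivially so if $\ell y>m$). Thus $X_j/j$ is tight. The root and the nodes of rank at least $j$ form a subtree with $X_j$ edges, and every node of $T$ is within distance $j$ of it. So $T$ has diameter at most $X_j+2j$. Placing a centre at every $j$th step of a tour around the subtree covers $T$ by at most $1+2X_j/j$ balls of radius $2j$. As $\eps$ is arbitrary, the rescaled trees are tight.

Conversely, suppose that $T$ is covered by $M$ balls of radius $j/2$. A node $v$ of rank at least $j$ has a descendant at distance $j$, and the centre of a ball containing that descendant is itself a descendant of $v$. Hence $X_j\le M\,\hyt(T)$, and tightness of the rescaled trees implies tightness of $X_j/\ell$. But if $t_j/\ell\to\infty$ along a subsequence, then Proposition~\ref{prop:track} with $t=t_j/2$ shows that $X_j/\ell\to\infty$ in probability along it.
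\end{proof}

\section{\bf Proof of Theorem~\ref{thm:product} and of the conjectures from \cite{DK}}

We need a bound on the width in terms of the function $\psi$. As in \cite{A12}, we apply a martingale inequality to the breadth-first queue.

\begin{lem}\label{lem:width}
For $0<t\le m$ and $p\ge1$, we have $\p{\wid(T)\ge C(\psi(t)+p)m/t}\le Ce^{-p}$.
\end{lem}

\begin{proof}
Let $(\xi_1,\dots,\xi_n)$ be a uniform permutation of $(d_1-1,\dots,d_n-1)$, and let $S_k=\sum_{i\le k}(\xi_i+1/n)$, so that $S_n=0$. By the cycle lemma, a suitable cyclic shift of $(\xi_i)$ is distributed as the sequence of increments of the breadth-first queue length of $T$. Each generation is at some time the content of the queue. Thus $\wid(T)$ is stochastically dominated by $1+2\max_k|S_k|$.

Let $r=\lfloor n/2\rfloor$ and $\lambda=t/m$. Since $S_k/(n-k)$ is a martingale, $|S_k|\le2\e[\,|S_r|\mid\xi_1,\dots,\xi_k]$ for $k\le r$. Doob's inequality and time reversal give
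\begin{equation}\label{eq:doob}
\p{\max_k|S_k|\ge y}\le2e^{-\lambda y/2}\,\e e^{\lambda|S_r|}.
\end{equation}
Now
\[
2S_r=\sum_{i\le r}(\xi_i-\xi_{n+1-i})-(\xi_{r+1}+1/n)\I{n\text{ odd}}.
\]
Given the unordered pairs $\{\xi_i,\xi_{n+1-i}\}$, the terms of the sum have independent uniform signs. Using $\cosh((a-b)/2)^2\le\cosh a\cosh b$ and $e^{|a|}\le2\cosh a$, we obtain
\[
\e e^{\lambda|S_r|}\le C\exp\Big(\frac12\sum_{i=1}^n\log\cosh(\lambda(d_i-1))\Big).
\]
For $d\ge2$ and $u=(d-1)\lambda$, concavity of the integrand gives
\[
(1-\lambda)^d-1+d\lambda=\int_0^\lambda d\big(1-(1-s)^{d-1}\big)\,\mathrm ds\ge\tfrac14\min(u,u^2).
\]
The left-hand sides, summed over all $d=d_i\ge2$, give $\psi(t)$. Both $\log\cosh u$ and $(d-1)\log\cosh\lambda$ are at most $\min(u,u^2)$, and the number of leaves is $1+\sum_{i:d_i\ge2}(d_i-1)$. Hence $\sum_i\log\cosh(\lambda(d_i-1))\le1+8\psi(t)$. The lemma now follows from \eqref{eq:doob}.
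\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
If $p\ge\psi(m)$ then $\wid(T)\le\dstat(0)\le2p$, and \eqref{eq:product} is immediate. Otherwise choose $t$ with $\psi(t)=p$. By Lemma~\ref{lem:basic}, we have $t\ge\ell\sqrt{2p}$, $\Lambda(t)\ge p$ and $h\le C\ell\log\sigma$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:width}, with probability at least $1-Ce^{-p}$,
\[
\hyt(T)\,\wid(T)\le(h+Ct)\,\frac{Cpm}t\le Cn(p^{1/2}\log\sigma+p).
\]
This proves \eqref{eq:product}. To deduce \eqref{eq:product2}, condition on the degree statistics, use $\sigma\le n$, and take $p=c\min(s^2,s\log n)$. The bound is trivial if $p<1$, and paths cause no difficulty since for them $\hyt\cdot\wid=n-1$.

We turn to \eqref{eq:product3}. If $T_\mu$ is finite with positive probability, then conditioning it to be finite gives a Bienaym\'e tree whose offspring mean is at most one. So we may assume that $\mu$ has mean at most one and that $\mu(0)>0$. Let $L$ be the number of leaves of $T_\mu$. For any degree statistics, $\sigma^2\le d_1(\dstat(0)-1)\le\dstat(0)^2$. Conditioning on the degree statistics and integrating \eqref{eq:product} therefore bounds the expectation in \eqref{eq:product3} by $C(1+\e\log L)$.

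Let $f_\mu$ be the generating function of $\mu$, and let $g=\e s^L$ for $s\in(0,1)$. Decomposing at the root gives $f_\mu(g)-g=\mu(0)(1-s)$. On the other hand, for $0\le z<1$,
\[
\frac{f_\mu(z)-z}{(1-z)^2}=\sum_{k\ge0}\Big(1-\sum_{i=0}^k\mu\big((i,\infty)\big)\Big)z^k\ge\mu(0),
\]
because all coefficients are non-negative and the constant term is $\mu(0)$. Hence $1-g\le(1-s)^{1/2}$. Taking $s=1-1/x$ shows that $\p{L\ge x}\le Cx^{-1/2}$ for all $x>1$, so $\e\log L\le C$.
\end{proof}

\end{document}
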